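\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\A}{\mathbb{A}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Frag}{\mathrm{Frag}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\HZ}{\mathrm{Homeo}_{\Z}(\R)}
\newcommand{\PSL}{\widetilde{\mathrm{PSL}}_2(\R)}

\begin{document}

\title{The exact commutator length of annulus maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We compute the commutator length of every homeomorphism of the closed annulus isotopic to the identity, in terms of its boundary values. For $C^r$-diffeomorphisms the same formula holds up to an error of $1$. It is exact outside explicit critical cases, in which it can fail. We also compute the fragmentation norm whenever it exceeds $4$. As a consequence, every orientation-preserving smooth diffeomorphism of the circle is a single commutator.
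\end{abstract}

\section{Introduction}

Let $\A=\R/\Z\times[0,1]$ and, for $0\le r\le\infty$, let $\Diff_0^r(\A)$ be the group of $C^r$-diffeomorphisms of $\A$ isotopic to the identity (homeomorphisms if $r=0$). We consider two conjugation-invariant norms in the sense of Burago, Ivanov and Polterovich \cite{BIP}. The \emph{commutator length} $cl_r(f)$ of an element of the commutator subgroup is the least number of commutators $[a,b]=aba^{-1}b^{-1}$ with product $f$. The \emph{fragmentation norm} $\Frag_r(f)$ is the least number of factors in a decomposition of $f$ into maps supported in closed discs that meet $\partial\A$ in at most one arc.

A lift $F$ of $f$ to $\R\times[0,1]$ induces two \emph{boundary maps} $F_0,F_1$. They lie in the group $\HZ$ of homeomorphisms of $\R$ commuting with $x\mapsto x+1$. Let $\tau$ be the translation number on this group and $\rho(f)=\tau(F_1)-\tau(F_0)$. Militon \cite{Mil} proved, for $r\ne2,3$, that $cl_r(f)$ is within $12$ of $|\rho(f)|/4$ and that $\Frag_r(f)$ is within $40$ of $|\rho(f)|$. He treats the boundary, a collar and the interior in turn, and each stage costs some factors. Since then, Fournier-Facio, Monod and Nariman \cite{FMN} have computed the bounded cohomology of $\Diff_0^r(\A)$, and Fukui and Yagasaki \cite{FY} have studied such norms by means of rotation angles for diffeomorphisms preserving a union of circles. Exact values are known in related groups. Eisenbud, Hirsch and Neumann \cite{EHN} found the commutator length in $\HZ$. Tsuboi \cite{Ts} showed that every orientation-preserving homeomorphism of a sphere is a commutator, and Bhat and Vlamis \cite{BV} proved the analogue for the open annulus, with no condition at the ends.

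We show that, for homeomorphisms of $\A$, the collar and the interior cost nothing. For $A\in\HZ$ put $m(A)=\min_x|A(x)-x|$. Let $N(f)$ be the least integer $n\ge1$ such that some lift $F$ of $f$ satisfies
\begin{equation}\label{eq:N}
m(F_0)<2n-1\quad\text{and}\quad m(F_1)<2n-1 .
\end{equation}

\begin{theorem}\label{thm:C0}
Every $f\ne\id$ in $\Diff_0^0(\A)$ satisfies $cl_0(f)=N(f)$.
\end{theorem}

Call $A\in\HZ$ \emph{$n$-critical} if $|\tau(A)|=2n-1$, or if $A$ is conjugate to the translation by $\pm(2n-1-\frac1q)$ for some integer $q\ge1$.

\begin{theorem}\label{thm:Cr}
Let $1\le r\le\infty$, let $f\neq\id$ belong to the commutator subgroup of $\Diff_0^r(\A)$, and let $n=N(f)$. Then $n\le cl_r(f)\le n+1$. If some lift satisfies \eqref{eq:N} and has no $n$-critical boundary map, then $cl_r(f)=n$.
\end{theorem}

For instance, $cl_r(f)=N(f)$ as soon as the restrictions of $f$ to both boundary circles have infinite order and no fixed point. Both kinds of critical maps are a real obstacle.

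\begin{theorem}\label{thm:fail}
\begin{enumerate}
\item There is $f\in\Diff_0^\infty(\A)$, fixing $\partial\A$ pointwise, with $\rho(f)=0$, $N(f)=1$ and $cl_r(f)=2$ for all $r\ge1$.
\item For $r\ge3$ and $n\ge1$, there are $f,f'\in\Diff_0^\infty(\A)$ having lifts with topologically conjugate boundary maps, such that $N(f)=N(f')=cl_r(f')=n$ and $cl_r(f)=n+1$.
\end{enumerate}
\end{theorem}

For the fragmentation norm, set $\varphi_i(F)=0$ if $F$ is the identity near $\R\times\{i\}$. Otherwise set $\varphi_i(F)=1$ if $F$ is the identity near some point of this line, and $\varphi_i(F)=\lfloor m(F_i)\rfloor+2$ if it is not. Let $\varphi(f)$ be the minimum of $\varphi_0(F)+\varphi_1(F)$ over all lifts.

\begin{theorem}\label{thm:frag}
For $0\le r\le\infty$ and $f\in\Diff_0^r(\A)$, we have $\varphi(f)\le\Frag_r(f)\le\max(\varphi(f),4)$.
\end{theorem}

The estimates of \cite{Mil} now take the following form.

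\begin{corollary}\label{cor:const}
For every $r$ and every $f\ne\id$ for which the norms are defined,
$$\frac12\le cl_0(f)-\frac{|\rho(f)|}4\le\frac74,\qquad \frac12\le cl_r(f)-\frac{|\rho(f)|}4\le\frac94,$$
$$1\le\Frag_r(f)-|\rho(f)|\le4 .$$
All the constants are optimal, except possibly $\frac94$, which for $r\geq1$ cannot be lowered below $2$.
\end{corollary}

We also obtain a differentiable version of the theorem of Eisenbud, Hirsch and Neumann. Its last assertion, for $r=\infty$, answers a question in the problem list of Nariman and Yazdi \cite[\S7.1]{NY}. The known bound was two commutators.

\begin{corollary}\label{cor:circle}
Let $1\le r\le\infty$, $r\neq2$. In the group of lifts of elements of $\Diff^r_+(S^1)$, every $A$ with $|\tau(A)|<2n-1$ is a product of $n$ commutators. In particular, every element of $\Diff^r_+(S^1)$ is a commutator.
\end{corollary}

\underline{Remark}: the group $\Diff_0^\infty(\A)$ is perfect \cite{Ry}, and \cite{Mil} uses the perfectness of $\Diff_0^r(\A)$ for all $r\ne2,3$. Theorem \ref{thm:Cr} does not depend on these results and includes $r=2,3$. We do not decide whether these two groups are perfect. Nor do we decide between $n$ and $n+1$ in every critical case.

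\medskip
As in \cite{EHN,Ts,BV}, we write $f$ as a commutator by finding a map $b$ conjugate to $fb$. Errors are moved along orbits by Mather's rolling-up argument \cite{Ma}, and we use the displacement tricks of Anderson \cite{An} and of \cite{BIP}. The additional idea is that replacing $f$ by a conjugate costs nothing, and that suitable conjugations cancel the remaining errors.

Section \ref{sec:red} reduces the statements on commutator length to two propositions, which are proved in Section \ref{sec:cl}. Section \ref{sec:frag} deals with the fragmentation norm and Section \ref{sec:crit} with Theorem \ref{thm:fail}. Three auxiliary lemmas are proved in the appendix.

\section{Translation numbers and commutators}\label{sec:red}

Let $T$ be the unit horizontal translation, of $\R$ or of $\R\times[0,1]$. Let $G$ be the group of all lifts of elements of $\Diff_0^r(\A)$. Any two lifted $C^r$-diffeomorphisms of the circle are the boundary maps of an element of $G$, which can be taken to be a product near each boundary line. We identify $A\in\HZ$ with $A\times\id$, and a homeomorphism $\nu$ of $[0,1]$ with the \emph{vertical} map $\id\times\nu$. The commutator subgroup of a group $H$ is written $H'$.

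\begin{theorem}[{\cite[Theorem 2.3]{EHN}}]\label{thm:EHN}
For $n\geq1$, the products of $n$ commutators in $\HZ$ are exactly the maps $A$ with $m(A)<2n-1$.
\end{theorem}

Recall that $m(A)\le|\tau(A)|$, and that $m(A)<k$ implies $|\tau(A)|\le k$ when $k$ is an integer. For $n\geq2$, the holonomy of a closed hyperbolic surface of genus $n$ gives a relation
\begin{equation}\label{eq:fuchs}
T^{2n-2}=[A,B]\,C
\end{equation}
in $\PSL\subset\HZ$. Here $C$ is a product of $n-1$ commutators, $B$ and $C$ are hyperbolic, and we may take $\tau(B)=0$. Since $\tau([A,B])+\tau(C)=2n-2$, Theorem \ref{thm:EHN} forces $\tau([A,B])=1$ and $\tau(C)=2n-3$. Conjugation by $x\mapsto-x$ sends $B$ to a conjugate of $B$. So there is a similar relation for $T^{-(2n-2)}$, with the same $B$ and opposite translation numbers.

The products of $n-1$ commutators form a connected subset of $\PSL$, and an element of this group with non-integral translation number is conjugate to a translation. Hence:
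\begin{equation}\label{eq:rot}
\text{the translation by $\theta\notin\Z$ is a product of $n-1$ commutators if }|\theta|<2n-3 .
\end{equation}
In particular $T\in G'$. We will prove the following two statements.

\begin{proposition}\label{prop:C0}
Let $r=0$. If $F\in G$ satisfies $m(F_0)<1$ and $m(F_1)<1$, then $F$ is a commutator.
\end{proposition}

\begin{proposition}\label{prop:Cr}
Let $r\ge1$, $n\geq1$ and $F\in G'$. Suppose that, for $i=0,1$, we have $|\tau(F_i)|<2n-1$ and $F_i$ is not $n$-critical. Then $F$ is a product of $n$ commutators in $G$.
\end{proposition}

\begin{proof}[Proof of Theorems \ref{thm:C0} and \ref{thm:Cr}]
A product of $n$ commutators lifts to one, so Theorem \ref{thm:EHN} gives $cl_r(f)\ge N(f)$. Let $F$ be a lift satisfying \eqref{eq:N}. If $r=0$, write $F_0$ and $F_1$ as products of $n$ commutators and extend the entries of the last $n-1$ to the strip. This gives $F=F'C$, where $C$ is a product of $n-1$ commutators and both boundary maps of $F'$ are commutators. Proposition \ref{prop:C0} applies to $F'$.

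If $r\ge1$, then $|\tau(F_i)|\le2n-1$. Proposition \ref{prop:Cr} always applies with $n+1$ in place of $n$, and it applies with $n$ when neither $F_i$ is $n$-critical.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:const}]
If $cl_r(f)=n$, then $|\rho(f)|\le4n-2$. Equality is obtained by extending to the strip the entries of $C$ in genus $n+1$ on one side, and their mirror images on the other.

If $|\rho(f)|<2k-1$, some lift has $|\tau(F_0)|,|\tau(F_1)|<k$. Taking $k=2n-1$, we see that $cl_0(f)=n+1\ge2$ implies $|\rho(f)|\ge4n-3$. The twist $(x+(4n-3)y,y)$ realizes equality. Taking $k=2n-2$, we see that $cl_r(f)=n+1\ge3$ implies $|\rho(f)|\ge4n-5$. The assertion about $2$ follows from Theorem \ref{thm:fail}.

Finally, $\tau(F_i)=0$ if $\varphi_i(F)\le1$, and otherwise $|\tau(F_i)|+1\le\varphi_i(F)\le\lfloor|\tau(F_i)|\rfloor+2$. This gives $\Frag_r(f)\ge|\rho(f)|+1$. There is a lift for which either $0$ lies between $\tau(F_0)$ and $\tau(F_1)$, or both numbers lie in $(0,1)$. Hence $\varphi(f)\le|\rho(f)|+4$. The two bounds are attained by a map supported in a disc and by the map induced by $B\times\id$.
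\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:circle}]
The group $\Diff^r_+(S^1)$ is perfect \cite{Ma,Th}, so $A\times\id\in G'$. If $A$ is not $n$-critical, apply Proposition \ref{prop:Cr} and restrict to the boundary. Otherwise $A$ lifts a map of finite order, so it is $C^r$-conjugate to a translation, and \eqref{eq:fuchs} or \eqref{eq:rot} applies.
\end{proof}

\section{Computation of the commutator length}\label{sec:cl}

\subsection{Notation and three lemmas}

Let $G_i\subset G$ consist of the maps equal to the identity near $\R\times\{1-i\}$, and let $K=G_0\cap G_1$. We write $g\equiv h$ if $gh^{-1}\in K'$. A \emph{band} is a set $\R\times J$, where $J\subset(0,1)$ is an interval. We identify $T$-invariant sets with their images in $\A$. A map is \emph{supported} in a set if it is the identity, and not merely a power of $T$, outside a compact subset of that set. It \emph{moves} a point if it moves the image of that point in $\A$.

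We use freely the fragmentation lemma and the extension theorems for surfaces (the Schoenflies and annulus theorems, and isotopy extension). In particular, a $T$-equivariant embedding of finitely many disjoint closed bands in an open band, which respects their order and their sides, extends to an element of $K$ supported in the open band. For $r=0$ we have $K=K'$, by fragmentation and because homeomorphisms supported in a disc are commutators \cite{An}.

A \emph{height} is an increasing diffeomorphism $t:(0,1)\to\R$ (a homeomorphism if $r=0$), used as a vertical coordinate. We put $\|g\|=\sup|t\circ g-t|$, and $\sigma$ denotes the vertical map $t\mapsto t+1$ of the open strip. Given finitely many elements of $G$, choose levels $y_j$, $j\in\Z$, tending to $0$ and $1$ so fast that these maps and their inverses send level $y_j$ between levels $y_{j-1}$ and $y_{j+1}$. If $t(y_j)=j/2$, all these maps satisfy $\|g\|\le1$. If $F$ moves points arbitrarily close to the upper boundary, we can also require that it move a point between $y_j$ and $y_{j+1}$ for every $j\ge0$. Such a height is called \emph{adapted}.

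\begin{lemma}\label{lem:chain}
Suppose that $W,c(W),\dots,c^p(W)$ are pairwise disjoint, that $k_0,\dots,k_p$ are supported in $W$, and that $k_p\cdots k_0=\id$. Then $\prod_jc^jk_jc^{-j}=[w,c]$ for some $w$ supported in $\bigcup_j c^j(W)$.
\end{lemma}

Next let $c$ be a diffeomorphism of the open strip which commutes with $T$ and satisfies $t\circ c\ge t+\frac12$. If $k\in K$ is supported in a set whose images under the powers of $c$ are pairwise disjoint, put $\hat k=\prod_{i\in\Z}c^ikc^{-i}$.

\begin{lemma}\label{lem:roll}
Let $k_0,\dots,k_p\in K$ be supported in such sets $W_0,\dots,W_p$. Suppose that $c^i(W_j)\cap W_l=\emptyset$ for $i\ge0$ and $l<j$, and that $\hat k_p\cdots\hat k_0=\id$. Then $k_p\cdots k_0=[w,c]$ for some $w\in K$.
\end{lemma}

\begin{lemma}\label{lem:loc}
\begin{enumerate}
\item Conjugation by a diffeomorphism of the open strip which commutes with $T$ and preserves the ends acts trivially on $K/K'$. Every class of $K/K'$ contains a map supported in any given open disc. Moreover $[G_0,G_1]\subset K'$.
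\item An element of $K'$ supported in an open band is a product of two commutators of maps supported in that band.
\item Let $\Delta_i$ be an open half-disc at the boundary circle $y=i$. Suppose that $k\in G'$ is the identity near every boundary point outside a compact subset of $\Delta_0\cup\Delta_1$. Then $k\equiv k_0k_1$, where $k_i$ is a product of two commutators of maps supported in $\Delta_i$.
\end{enumerate}
\end{lemma}

Products of two commutators will be used in the following form. If $h=[a,b][a',b']$, then $(v_1,\dots,v_6)=(b',a',(a'b')^{-1},b,a,(ab)^{-1})$ satisfies
\begin{equation}\label{eq:six}
v_6\cdots v_1=\id,\qquad v_6^{-1}\cdots v_1^{-1}=h .
\end{equation}

\subsection{Removing an error supported in the interior}

In this subsection, maps are $C^r$-diffeomorphisms of the open strip commuting with $T$, and $\delta=10^{-3}$.

\begin{lemma}\label{lem:band}
Let $g_1,\dots,g_{24}$ satisfy $\|g_j\|\le\delta$, and suppose that each of them moves a point of $\{|t|\le\delta\}$. There is a map $Q$, equal to the identity on $E=\{|t|\le\frac13\}$, with the following property. For every $h\in K'$ supported in $\{|t|<\frac13\}$, there are $v_j\in K$ supported in $\{|t|<0.4\}$ such that
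$$hQ=(v_{24}g_{24}v_{24}^{-1})\cdots(v_1g_1v_1^{-1}).$$
\end{lemma}

\begin{proof}
Let $\Gamma=\{t=0\}$. We first show that a product of conjugates of two of the $g_j$ can push $\Gamma$ off itself. In this part of the proof all conjugating maps are supported in $\{|t|<0.1\}$.

Let $g$ be one of the $g_j^{\pm1}$, moving a point $z$ near $\Gamma$. Choose a smooth essential circle $\gamma\subset\{|t|<3\delta\}$ through $z$ such that $g(z)$ lies strictly above $\gamma$. Let $\Omega$ be the component of the complement of $\gamma\cup g(\gamma)$ which contains the lower end. If $\partial\Omega\subset g(\gamma)$, then $\Omega$ is the whole region below $g(\gamma)$, and its closure contains $g(z)$. This is impossible, as $\Omega$ lies below $\gamma$. So some point of $\gamma\setminus g(\gamma)$ is joined to the lower end by a smooth arc in $\Omega$.

Conjugate $g$ so that $\gamma$ becomes $\Gamma$ and this arc becomes a vertical ray. Then $g(\Gamma)$ misses $J\times(-\infty,0]$ for some arc $J$ of the circle. After a further conjugation by a map preserving each level, $J$ can be any prescribed proper closed arc.

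Cover the circle by two such arcs $J_1,J_2$. Apply the above to $g_1$ and, upside down, to $g_2^{-1}$. For some $\eta>0$, the curve $\gamma_1=g_1(\Gamma)$ satisfies $t>\eta$ over $J_1$, and $\gamma_2=g_2^{-1}(\Gamma)$ satisfies $t<-\eta$ over $J_2$. Conjugating $g_1$ by a vertical map supported in $\{t<0\}$, we may also assume that $t>-\eta$ on all of $\gamma_1$. Likewise we may assume that $t<\eta$ on $\gamma_2$. On every vertical line, $\gamma_1$ is now above $\gamma_2$. Thus $p=g_2g_1$ sends $\Gamma$ strictly above itself.

If $D$ is a thin band around $\Gamma$, then $p^{-1}(D),D,p(D)$ are disjoint and lie in this order in $\{|t|<0.4\}$. Fix a vertical map $\lambda$ such that $\lambda^{-1}(E),E,\lambda(E)$ have the same properties. After a conjugation supported in $\{|t|<0.4\}$, we have $p=\lambda$ on $\lambda^{-1}(E)\cup E$. In the same way, a product $p'$ of conjugates of $g_4$ and $g_3$ equals $\lambda^{-1}$ on $E\cup\lambda(E)$. So $q=p'p$ is the identity on $\lambda^{-1}(E)\cup E$. For $v$ supported in $E$,
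$$p'(vpv^{-1})=(\lambda^{-1}v\lambda)\,v^{-1}q,$$
and the three factors on the right have disjoint supports.

Do this for each of the six consecutive groups of four maps. We obtain $q_1,\dots,q_6$, and we put $Q=q_6\cdots q_1$. Any six maps $v_l$ supported in the interior of $E$ give the product
$$\lambda^{-1}(v_6\cdots v_1)\lambda\cdot(v_6^{-1}\cdots v_1^{-1})\cdot Q .$$
Lemma \ref{lem:loc}(2) and \eqref{eq:six} finish the proof.
\end{proof}

\begin{proposition}\label{prop:absorb}
There is $\epsilon>0$ with the following property. Suppose that $\|F\|\le\epsilon$ and $\|c\sigma^{-1}\|\le\epsilon$, and that $F$ moves a point of $\{|t-s|\le\epsilon\}$ for every $s\ge\frac12$. Then, for every $h\in K'$ supported in $\{|t|<\frac14\}$, there are $u,w\in K$ with $[u,F]\,h=[w,c]$.
\end{proposition}

\begin{proof}
Put $e_j=c^{-j}Fc^j$. For $j\le24$, put $s_j=e_{24}^{-1}\cdots e_{j+1}^{-1}$ (so $s_{24}=\id$) and $g_j=s_je_js_j^{-1}$. If $\epsilon$ is small, then $\|s_j\|\le\delta$ for $0\le j\le24$, and $g_1,\dots,g_{24}$ satisfy the hypotheses of Lemma \ref{lem:band}. For $v_j$ as in that lemma and $u_j=s_j^{-1}v_js_j$, we have
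$$P:=[u_{24},e_{24}]\cdots[u_1,e_1]=(v_{24}g_{24}v_{24}^{-1})\cdots(v_1g_1v_1^{-1})\,s_0 .$$
Each $[u_j,e_j]$ belongs to $K'$ and is supported in $\{|t|<0.45\}$.

Choose $h_0\in K$, supported in $\{|t|<\frac13\}$, such that $h_0s_0$ is the identity on $\{|t|\le0.3\}$. By Lemma \ref{lem:loc}(1) we may take $h_0\in K'$. Then $\xi=h_0Qs_0$ is a possible value of $P$. Hence $\xi$ belongs to $K'$ and is supported in $\{0.3\le|t|\le0.45\}$. Moreover $P$ can take the value $h_1\xi=\xi h_1$, for any $h_1\in K'$ supported in $\{|t|<\frac14\}$.

Repeat this with $e_{25},\dots,e_{48}$ and with bands centred at $t=\frac12$. We get $\xi'\in K'$, supported in $\{0.3\le|t-\frac12|\le0.45\}$, such that $P'=[u_{48},e_{48}]\cdots[u_{25},e_{25}]$ can take the value $\xi'h_2$, for any $h_2\in K'$ supported in $\{|t-\frac12|<\frac14\}$.

The two families now cancel each other. Split $\xi=\xi_+\xi_-$ and $\xi'=\xi'_+\xi'_-$ into their upper and lower parts, and put
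$$\zeta=\xi_+\cdot c\xi_-c^{-1},\qquad \zeta'=c^{-1}\xi'_+c\cdot\xi'_- .$$
These maps lie in $K'$ and satisfy $\hat\zeta=\hat\xi$ and $\hat\zeta'=\hat\xi'$. They are supported in $\{|t-\frac12|<\frac14\}$ and $\{|t|<\frac14\}$ respectively. Take $h_2=\zeta^{-1}$ and $h_1=\zeta'^{-1}h^{-1}$. Then
$$\hat P'\hat P\hat h=\hat\xi'\,\hat h_2\,\hat\xi\,\hat h_1\,\hat h=\id .$$
For $u=\prod_{j=1}^{48}c^ju_jc^{-j}$, we have $[u,F]=\prod_jc^j[u_j,e_j]c^{-j}$, and the factors have disjoint supports. Apply Lemma \ref{lem:roll} to $k_0=h$ and $k_j=c^j[u_j,e_j]c^{-j}$.
\end{proof}

\begin{corollary}\label{cor:int}
Let $F=h[a,b]$, where $a,b\in G$ and $h\in K'$. Then $F$ is a commutator in $G$ in each of the following cases.
\begin{enumerate}
\item $b=B\times\id$, and $F$ moves points arbitrarily close to the boundary.
\item $r=0$, and for some height we have $b=B\times\sigma$, $\|F\|<\infty$ and $\|a\|<\infty$, and $F$ moves a point in every band of height $2$ that is high enough.
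\end{enumerate}
\end{corollary}

\begin{proof}
In case 1, we may assume by symmetry that the moved points accumulate on the upper boundary, and we take a height adapted to $F$ and $a$. In both cases, divide the height by a large constant. The unit translation $\sigma$ of the new height commutes with $b$, and Proposition \ref{prop:absorb} applies to $F$, $h$ and $c=a\sigma$. It gives $[u,F]h=[w,c]$.

In case 2, $c$ belongs to $G$. In case 1, replace $\sigma$ by a vertical element of $K$ that agrees with it on the support of $w$. This puts $c$ in $G$ and does not change $[w,c]$. In both cases $[c,b]=[a,b]$, so
$$uFu^{-1}=[u,F]\,h\,[c,b]=[w,c][c,b]=w\,[c,w^{-1}b]\,w^{-1}.\qedhere$$
\end{proof}

\subsection{Case $r=0$}

We prove Proposition \ref{prop:C0}. If $F$ moves no point near the boundary, the hypothesis forces $F\in K$. We treat this case first.

\subsubsection{Maps supported in the interior}

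Choose an isotopy $(\Phi_\theta)_{0\le\theta\le1}$ from $\id$ to $F$, supported in a band $E$. Choose commuting vertical homeomorphisms $\alpha,\beta$ such that the bands $E_{k,l}=\alpha^k\beta^l(E)$, $(k,l)\in\Z^2$, are pairwise disjoint. A family $(g_{k,l})$ of maps supported in $E$ defines a bijection of the strip, acting on $E_{k,l}$ as the conjugate of $g_{k,l}$ by $\alpha^k\beta^l$. The widths of the bands tend to $0$, so this bijection belongs to $G$ if $g_{k,l}\to\id$ uniformly as $(k,l)\to\infty$.

Let $\psi$ be the bijection given by $F$ for $k\ge0$, $l=0$, and by $\id$ for the other indices. Then $[\psi\beta,\alpha]=[\psi,\alpha]=F$. Let $\theta(k,l)\in[0,1)$ be the argument of the point $(k,l)$ divided by $2\pi$, with $\theta(0,0)=0$. Let $g$ be the bijection given by the maps $\Phi_{\theta(k,l)}$. It commutes with $F$, so
$$F=[g\psi\beta g^{-1},\,g\alpha g^{-1}].$$
The bijections $g\alpha g^{-1}\alpha^{-1}$ and $g\psi\beta g^{-1}\beta^{-1}$ are given by the families
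$$\Phi_{\theta(k,l)}\Phi_{\theta(k-1,l)}^{-1}\qquad\text{and}\qquad \Phi_{\theta(k,l)}\,\psi_{k,l}\,\Phi_{\theta(k,l-1)}^{-1}.$$
Both families tend to $\id$. Indeed, the increments of $\theta$ tend to $0$ except across the positive horizontal axis, where the jump from $\Phi_1=F$ to $\Phi_0=\id$ is compensated by $\psi$. Thus both entries of the commutator belong to $G$.

\subsubsection{Solving the equation on the boundary}

We now assume, by symmetry, that $F$ moves points arbitrarily close to the upper boundary. We need a decomposition $F_i=[A_i,B]$ with the same $B$ for $i=0,1$.

Fix $i$, and choose $x_0,x_1$ such that $x_0$ and $F_i(x_0)$ both lie in $(x_1-1,x_1)$. Let $I\ni x_0$ and $J\ni x_1$ be short closed intervals centred at these points. Define $B_i\in\HZ$ so that $B_i$ sends $J$ onto the gap between $I$ and $I+1$, and $B_i^{-1}$ sends $I$ onto the gap between $J-1$ and $J$. As $I$ and $J$ are short, we can require that $B_i-\id-F_i^{-1}$ increase on $J$ and that $B_i^{-1}-\id-F_i$ increase on $I$.

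Then $B_i-\id$ and $B_i-F_i^{-1}$ increase strictly and change sign on $J$. So do $B_i^{-1}-\id$ and $B_i^{-1}-F_i$ on $I$. Hence $B_i$ and $F_iB_i$ each have exactly two fixed points modulo $1$, one attracting and one repelling. All such maps are conjugate in $\HZ$. After conjugating $F$, we may therefore assume that $B_0=B_1=B$ and $F_iB=A_iBA_i^{-1}$.

\subsubsection{Solving the equation near the boundary}

Take a height $s$ adapted to $F$, and measure distances in the coordinates $(x,s)$. The next lemma uses the classical construction of a conjugacy as a limit of iterates.

\begin{lemma}\label{lem:fast}
There is a vertical map $\nu$ with $\nu(s)\ge s+10$ such that $b=B\times\nu$ satisfies $Fb=w(F_1b)w^{-1}$ on the open strip. Here $w$ is a homeomorphism commuting with $T$, whose displacement tends uniformly to $0$ as $s\to+\infty$.
\end{lemma}

\begin{proof}
Put $c=Fb$, $c_0=F_1b$ and $e=c_0^{-1}c=b^{-1}F_1^{-1}Fb$. We choose $\nu$ so that, for $g\in\{c,c_0\}$,
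\begin{equation}\label{eq:fast}
|g^{-n}e^{\pm1}(z)-g^{-n}(z)|\le2^{3-s(z)}\quad\text{if }s(z)\ge2\text{ and }0\le n\le s(z).
\end{equation}
Let $\nu(s)=s+10$ for $s\le0$, and let $\nu$ be affine with slope $\lambda_j\ge1$ on $[j,j+1]$ for $j\geq0$. Once $\nu$ is known on $(-\infty,j]$, the maps $g^{-n}$ are known on $\{s\le j+9\}$. By uniform continuity, there is $\eta_j>0$ such that \eqref{eq:fast} holds on $\{j+2\le s\le j+3\}$ provided that $e^{\pm1}$ displaces the points of this band by at most $\eta_j$.

This is the case if $\lambda_j,\dots,\lambda_{j+3}$ are large enough. A large $\lambda_j$ sends the band to a region where the horizontal displacement of $F_1^{-1}F$ is small. The other three slopes make the vertical displacement of $e^{\pm1}$ small, because $\|F\|\le1$. Each slope is subject to finitely many lower bounds, all known by the time it is chosen, so $\nu$ exists.

Both $c$ and $c_0$ increase $s$ by at least $9$. By \eqref{eq:fast}, the sequences $c^{-n}c_0^n$ and $c_0^{-n}c^n$ converge locally uniformly. Their limits are mutually inverse, and they displace a point $z$ with $s(z)\ge2$ by at most $2^{4-s(z)}$. The first limit $w$ satisfies $cw=wc_0$.
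\end{proof}

Near the upper boundary, $w$ extends by the identity and $F=[wA_1,b]$. Now apply the lemma upside down to $F^{-1}$ and $B^{-1}$. We obtain a choice of $\nu$ near the lower boundary and a map $w'$ such that $F^{-1}b^{-1}=w'F_0^{-1}b^{-1}w'^{-1}$ there. This is equivalent to $F=[b^{-1}w'bA_0,b]$.

Join the two germs of $\nu$ by a vertical map with no interior fixed point, and extend the germs $wA_1$ and $b^{-1}w'bA_0$ to an element $a\in G$. Then $F=h[a,b]$ with $h\in K=K'$. Let $t$ be a height in which $\nu$ is the unit translation. Near both ends, a fundamental domain of $\nu$ has $s$-height at least $10$. So $\|F\|$ and $\|a\|$ are finite for $t$, and every high fundamental domain contains a point moved by $F$. Corollary \ref{cor:int}(2) completes the proof of Proposition \ref{prop:C0}.

\subsection{Case $r>0$}

Call $A\in\HZ$ \emph{flexible} if $|\tau(A)|<1$ and $A$ is not $1$-critical. The second condition means that $A^q\ne T^{\pm(q-1)}$ for all $q\ge1$. Fix a hyperbolic element $B\in\PSL$ with $\tau(B)=0$.

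\begin{proposition}\label{prop:germ}
If $F\in G'$ has flexible boundary maps, there are $g,w\in G$ such that $gFg^{-1}\equiv[w,B]$.
\end{proposition}

The proof has four steps. The first three concern germs along a boundary line and are carried out on both lines. We describe them for $y=0$, and write $\bar g$ for the boundary map of a germ $g$. Germs prescribed along disjoint closed intervals, and compatible with a given boundary diffeomorphism, can be glued by a partition of unity in $x$. Indeed, their derivatives along the boundary are triangular with positive diagonal. Since $B$ is conjugate to its mirror image, we may assume that $\tau(\bar F)\ge0$ and that $\bar F(x)>x$ somewhere.

\subsubsection{First step: a short return of $F$}

We find points $p<p'$ and an integer $j\ge1$ such that:
\begin{itemize}
\item the points $p,\bar F(p),\dots,\bar F^j(p)$ are distinct modulo $1$, and $\bar F^j(p)=p'$ modulo $1$;
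\item $\bar F>\id$ on $[p,p']$, and $\bar F(p')<p+1$.
\end{itemize}
If $\tau(\bar F)=0$, take any $p$ with $\bar F(p)>p$, and $j=1$, $p'=\bar F(p)$. Otherwise $Z=T\bar F^{-1}$ satisfies $\id<Z<T$. For each $p$, there is $j\ge1$ with $Z^j(p)\le p+1<Z^{j+1}(p)$. If the first inequality were always an equality, then $j=1/\tau(Z)$ would be constant and $\bar F^j=T^{j-1}$, which is excluded. So for some $p$, the point $p'=Z^{-j}(p+1)$ lies in $(p,Z(p))$. The points $Z^i(p')$, $0\le i\le j$, increase from $p'$ to $p+1$, so they are distinct modulo $1$. The required properties follow.

Choose $I=[\alpha,\beta]$ containing $[p,p']$ in its interior, with $\bar F>\id$ on $I$ and $\bar F(\beta)<\alpha+1$. Conjugate $F$ by a map fixing $(p',0)$ and supported near this point. We may then assume that, near $(p,0)$, the map $F^j$ is the horizontal translation by $d=p'-p$, modulo $T$. Fix a small interval $U\ni p$ along which this holds. We take $U$ and $U+d$ in the interior of $I$, and $U,\bar F(U),\dots,\bar F^j(U)$ disjoint modulo $1$.

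\subsubsection{Second step: a germ $b$ such that $b$ and $Fb$ have simple dynamics}

Choose $\bar F(\beta)<z_1<z_2<z_3<z_4<\alpha+1$ such that $\bar F>\id$ on $[z_2-1,z_1]$. This holds if $z_1$ is close to $\bar F(\beta)$ and $z_2$ is close to $\alpha+1$. Let $\eta=d/L$, where $L$ is a large integer. There is a lifted circle diffeomorphism $\bar b$ such that:
\begin{itemize}
\item $\bar b(x)=x-\eta$ on $I$;
\item $\bar b=\bar F^{-1}$ at $z_1$ and $z_2$, and $\bar b<\min(\bar F^{-1},\id)$ on $(z_1,z_2)$;
\item $\bar b=\id$ at $z_3$ and $z_4$, and $\bar b>\id$ on $(z_3,z_4)$;
\item $\bar F^{-1}<\bar b<\id$ at all other points, modulo $1$.
\end{itemize}
Indeed, all the bounds are increasing functions, and the prescribed values
$$\beta-\eta,\quad\bar F^{-1}(z_1),\quad\bar F^{-1}(z_2),\quad z_3,\quad z_4,\quad\alpha+1-\eta$$
are in increasing order. Modulo $1$, the fixed points of $\bar b$ are $z_3$ (repelling) and $z_4$ (attracting). Those of $\bar F\bar b$ are $z_2$ (repelling) and $z_1$ (attracting).

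We are free to choose the germs at $z_2$ and $z_3$. We choose $\bar b$, and a germ $b$ extending it, so that $b$ near $(z_3,0)$ and $Fb$ near $(z_2,0)$ are translates of the germ of $B\times\id$ at a repelling point. Along $I$, we take $b(x,y)=(x-\eta,y)$.

\subsubsection{Third step: making both maps conjugate to $B$}

Let $g$ be a germ whose boundary map has two fixed points modulo $1$, an attracting one $z$ and a repelling one near which $g$ is conjugate to $B$. Let $V$ be a small interval around $z$. \emph{Some conjugate of $B$ has the same germ as $g$ outside $V$, modulo $T$.} To see this, extend the local conjugacy $\phi$ by the formula $\phi=g^k\phi B^{-k}$ along the whole basin of repulsion, whose image is $(z,z+1)$. Keep $\phi$ near a large compact subinterval of the basin, and extend it arbitrarily to a germ commuting with $T$. Then $\phi B\phi^{-1}$ is as required.

Apply this to $b$, with $V$ a very small interval around $z_4$, on both boundary lines. We obtain a conjugate $b_0$ of $B$ in $G$. Since $\bar F(z_4)>z_4$, the map $\bar F\bar b_0$ has the same fixed points as $\bar F\bar b$.

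The forward orbit of $z_1$ under $\bar b_0$ moves to the left and crosses $I$ by steps of length $\eta$. As $L$ is large, it has six consecutive points in $U$. It visits their translates by $d=L\eta$ earlier. Choose a half-disc $\Delta$ around $(\bar b_0(z_1),0)$ so small that the following hold. Its images under $b_0$ are pairwise disjoint until they have crossed $U$. On those which lie along $I$, the map $b_0$ is the translation by $-\eta$. On the union $D$ of the six images along $U$, the map $F^j$ is the translation by $d$, and $D,F(D),\dots,F^j(D)$ are pairwise disjoint.

Now apply the statement in italics to $Fb_0$, with an interval $V$ around $z_1$ such that $b_0(\overline V)\subset\Delta$, again on both lines. We obtain a conjugate $c_0$ of $B$ in $G$. The map $k=F^{-1}c_0b_0^{-1}$ lies in $G'$ and satisfies the hypothesis of Lemma \ref{lem:loc}(3) for the two half-discs $\Delta_0,\Delta_1$ just constructed. Thus $k\equiv k_0k_1$, where $k_i$ is a product of two commutators supported in $\Delta_i$.

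\subsubsection{Fourth step: cancelling the error}

Choose $v_1,\dots,v_6$, supported in $\Delta_0$, satisfying \eqref{eq:six} with $h=k_0^{-1}$. Let the six half-discs of $D$ be $b_0^{a+l}(\Delta_0)$ for $1\le l\le6$. Put
$$v=\prod_{l=1}^6b_0^{a+l}v_lb_0^{-(a+l)},\qquad u_0=\prod_{i=1}^jF^ivF^{-i}.$$
Then
$$[u_0,F^{-1}]=v^{-1}\cdot F^jvF^{-j}=v^{-1}\cdot b_0^{-L}vb_0^{L}.$$
So $[u_0,F^{-1}]k_0$ is supported along the $b_0$-orbit of $\Delta_0$. In the order of this orbit, its nontrivial pieces are copies of $k_0$, then of $v_1,\dots,v_6$, then of $v_1^{-1},\dots,v_6^{-1}$. Their ordered product is
$$(v_6^{-1}\cdots v_1^{-1})(v_6\cdots v_1)\,k_0=\id .$$
Lemma \ref{lem:chain} gives $[u_0,F^{-1}]k_0=[w_0,b_0]$. Do the same at the other boundary, and put $u=u_0u_1$ and $w=w_0w_1$. The two constructions take place in disjoint collars, so
$$uF^{-1}u^{-1}=[u,F^{-1}]\,k\,b_0c_0^{-1}\equiv[w,b_0]\,b_0c_0^{-1}=(wb_0w^{-1})\,c_0^{-1}.$$
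Modulo $K'$, the map $uFu^{-1}$ is therefore the product of a conjugate of $B$ and a conjugate of $B^{-1}$. This proves Proposition \ref{prop:germ}.

\subsubsection{Proof of Proposition \ref{prop:Cr}}

If $n=1$, combine Proposition \ref{prop:germ} and Corollary \ref{cor:int}(1). Let $n\ge2$, and take $B$ as in \eqref{eq:fuchs}. For $i=0,1$ we choose a translation $R_i$ such that $F_iR_i^{-1}$ is flexible, together with a decomposition $R_i=[A_i,B]C_i$ in which $C_i$ is a product of $n-1$ commutators in $\PSL$.

\emph{First kind: $|\tau(F_i)|<2n-2$.} Let $R_i$ range over the translations by $\theta\in[-(2n-3),2n-3]$. Then $\tau(F_iR_i^{-1})$ covers the interval of radius $2n-3$ around $\tau(F_i)$, which overlaps $(-1,1)$. So we can choose $\theta\notin\Z$ such that this number is irrational and lies in $(-1,1)$. Take $A_i=\id$ and use \eqref{eq:rot}.

\emph{Second kind: $|\tau(F_i)|\ge2n-2$.} Take $R_i=T^{\pm(2n-2)}$, with the sign of $\tau(F_i)$, and use \eqref{eq:fuchs} or its mirror image. The map $F_iR_i^{-1}$ is flexible because $F_i$ is not $n$-critical.

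Extend the $A_i$ and the entries of the $C_i$ to the strip, as products near the boundary. We get $R=[a,B]C\in G'$, equal to $R_i$ near $y=i$, where $C$ is a product of $n-1$ commutators. By Lemma \ref{lem:loc}(1), the group $G_i$ commutes modulo $K'$ with $[a,B]$ if $i$ is of the first kind, and with $R$ if $i$ is of the second kind. Since $G=G_0G_1$, every conjugate of $R$ is congruent to $[a,B]C'$ for some conjugate $C'$ of $C$.

Proposition \ref{prop:germ} gives $gFR^{-1}g^{-1}\equiv[w,B]$. Hence
$$(ag)F(ag)^{-1}\equiv a[w,B]a^{-1}\,[a,B]\,C'=[aw,B]\,C' .$$
The boundary maps of $[aw,B]$ are not powers of $T$. Otherwise one of them would be the identity, by Theorem \ref{thm:EHN}. The corresponding boundary map of $[w,B]$, which is flexible, would then be conjugate to $[A_i,B]^{-1}$. But this map is the identity or has translation number $\pm1$. So Corollary \ref{cor:int}(1) shows that $(ag)F(ag)^{-1}C'^{-1}$ is a commutator, and $F$ is a product of $n$ commutators. \qed

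\section{Computation of the fragmentation norm}\label{sec:frag}

We prove Theorem \ref{thm:frag}. The count on the boundary is that of \cite[Section 4]{Mil}. What is new is that the interior requires no further factor.

\subsection{Lower bound}

Write $f$ as a product of $k$ maps supported in discs, $k_i$ of which meet the circle $y=i$. Then $k_0+k_1\le k$. Lift each factor by the identity outside its disc, and let $F$ be the product of the lifts. If $k_i\le1$, then clearly $\varphi_i(F)\le k_i$. If $k_i\ge2$, consider a fixed point of the first of the $k_i$ factors to act. Each of the others displaces points of the line by less than $1$, so $m(F_i)<k_i-1$. Again $\varphi_i(F)\le k_i$.

\subsection{Upper bound}

Call $g\in G$ \emph{elementary} if it is the identity on a strip $V\times[0,1]$, where $V$ is an open arc, and is supported in $\{y<\frac13\}$ or in $\{y>\frac23\}$.

Near $y=0$, the map $F$ is a product of $\varphi_0(F)$ elementary maps. This is clear if $\varphi_0(F)\le1$. Otherwise let $x_0$ realize $m=m(F_0)$. If $m<1$, there is an elementary $g$ equal to $F$ near $(x_0,0)$, and $\varphi_0(g^{-1}F)\le1$. If $m\ge1$, say $F_0(x_0)=x_0+m$, there is an elementary $g$ sending $x_0+\lfloor m\rfloor-\eta$ to $x_0+m$, for small $\eta>0$. Then $\varphi_0(g^{-1}F)<\varphi_0(F)$, and we conclude by induction. The same holds near $y=1$.

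For a lift realizing $\varphi(f)$, we thus have $F=hg_1\cdots g_k$, where $k=\max(\varphi(f),4)$, $h\in K$, and the $g_j$ are elementary, possibly trivial. Lower and upper factors commute, so by symmetry we may assume that $g_1$ and $g_2$ are lower ones. We may also assume that the corresponding arcs $V_j$ have disjoint closures.

Let $E$ be an open band containing the support of $h$. By fragmentation, $h=h_p\cdots h_1$, where each $h_j$ is supported in $E$ and is the identity on $V_1\times[0,1]$ or on $V_2\times[0,1]$. Choose a vertical $\nu\in K$ such that $E,\nu(E),\dots,\nu^p(E)$ are disjoint and all but the first lie in $\{y>\frac13\}$. Put $c=g_1g_2\nu$, so that
$$F=(hc)\,(\nu^{-1}g_3g_4)\,g_5\cdots g_k .$$
It suffices to show that each of the two brackets has fragmentation norm at most $2$.

Let $\chi$ be a bump function supported in $V_2$ and equal to $1$ on a smaller arc. Put $\nu'(x,y)=(x,(1-\chi(x))y+\chi(x)\nu(y))$ and $\nu''=\nu'^{-1}\nu$. Then $\nu'$ commutes with $g_2$, so $c=(g_1\nu')(g_2\nu'')$. Each factor is the identity on a vertical strip and near one boundary circle, and is therefore supported in a disc. The same argument applies to $g_4^{-1}g_3^{-1}\nu$, which settles the second bracket.

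Let $h'=\prod_{j=1}^p\nu^jh_j\nu^{-j}$. The map $hc$ agrees with $\nu$ on $E,\dots,\nu^{p-1}(E)$. By Lemma \ref{lem:chain}, $h'h^{-1}=[w,hc]$ for some $w$, so $h'c$ is conjugate to $hc$. Group the commuting factors of $h'$ as $h'=h_1'h_2'$, where $h'_i$ is the identity on $V_i\times[0,1]$. The map $h'_2$ commutes with $g_1$ and $\nu'$. Hence
$$h'c=(h'_1g_1\nu')\,(h'_2g_2\nu''),$$
and both factors are again supported in discs. \qed

\section{The critical cases}\label{sec:crit}

We prove Theorem \ref{thm:fail}. All the examples are smooth, so they are products of commutators by \cite{Ry}. By Theorem \ref{thm:Cr}, it is enough to exclude the value $N(f)$.

\subsection{An obstruction from the normal derivative}

Let $f(x,y)=(x,\nu(y))$, where $\nu'(0)\ne1$. Suppose that $f=[a,b]$ with $a$ and $b$ of class $C^1$. Their restrictions to the lower circle commute, so they preserve a common probability measure $\mu$. By the chain rule,
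$$g\longmapsto\int\log\frac{\partial(y\circ g)}{\partial y}(x,0)\,d\mu(x)$$
is a homomorphism from the group generated by $a$ and $b$ to $\R$. It takes the value $\log\nu'(0)\neq0$ at $f$, a contradiction.

\subsection{An obstruction from rigidity}

We use a theorem of Ghys \cite{Gh}. For $3\le r\le\infty$, a $C^r$ action on the circle of the fundamental group of a closed surface of genus $g\geq2$, with Euler number $\pm(2g-2)$, is $C^r$-conjugate to an action by M\"obius maps.

Let $\phi$ be a lifted smooth circle diffeomorphism with exactly two fixed points modulo $1$. Suppose that both are hyperbolic and that the product of their multipliers is not $1$. If $T^{2n-1}\phi$ and $T^{2n-1}\phi^{-1}$ were both products of $n$ commutators of class $C^r$, then $T^{4n-2}$ would be a product of $2n$ of them. This would give an action of genus $2n$ with Euler number $\pm(4n-2)$, whose image contains the circle map induced by $\phi$. That map is not $C^1$-conjugate to a M\"obius map. So, after replacing $\phi$ by $\phi^{-1}$ if necessary, $T^{2n-1}\phi$ is not a product of $n$ commutators of class $C^r$.

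Choose a smooth $f$ with a lift such that $F_0=T^{-(2n-2)}$ and $F_1=T^{2n-1}\phi$. This is the only lift satisfying \eqref{eq:N}, and no lift does so for a smaller integer. Hence $N(f)=n$ and $cl_r(f)=n+1$.

On the other hand, the element $C$ of \eqref{eq:fuchs} in genus $n+1$ is topologically conjugate to $F_1$. Both $C$ and $F_0$ are products of $n$ commutators in $\PSL$. Extending their entries to the strip gives $f'$ with $N(f')=cl_r(f')=n$. \qed

\appendix
\section{Appendix: commutators with controlled support}

\begin{proof}[Proof of Lemma \ref{lem:chain}]
Take $w=\prod_{j=0}^{p-1}c^j(k_j\cdots k_0)c^{-j}$, and compare the two sides on each $c^j(W)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:roll}]
Put $k_j^+=\prod_{i\ge0}c^ik_jc^{-i}$ and $w=k_p^+\cdots k_0^+$. This map is the identity near the lower end. Near the upper end it equals $\hat k_p\cdots\hat k_0=\id$. So $w\in K$. We have $k_j^+=k_j\cdot ck_j^+c^{-1}$, and $k_l$ commutes with $ck_j^+c^{-1}$ for $l<j$. Hence $w=k_p\cdots k_0\cdot cwc^{-1}$.
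\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:loc}]
(1) Such a diffeomorphism agrees on any compact band with an element of $K$, which gives the first assertion. For the second, fragment an element of $K$ and conjugate each factor into the given disc. For the third, note that every element of $G_i$ is the product of an element of $K$ and a map supported in a thin collar, and that maps supported in disjoint collars commute.

(2) This is the argument of \cite{BIP}. Write $h=h_1\cdots h_p$, where each $h_j$ is a commutator in $K$. Conjugating by a map that is the identity on the support of $h$, we may assume that all the entries are supported in a compact sub-band $W$ of the given band. Choose $c$ supported in the given band such that $W,\dots,c^p(W)$ are disjoint. By Lemma \ref{lem:chain},
$$h\cdot\prod_{j=1}^pc^jh_j^{-1}c^{-j}=[w,c].$$
A product of commutators whose entries lie in disjoint bands is a single commutator, so $h$ is a product of two.

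(3) Since $G=G_0G_1$, part (1) gives $G'=G_0'G_1'$. Write $k=g_0g_1$ with $g_i\in G_i'$. The germ of $g_0$ along $y=0$ extends to a map $k_0$ supported in $\Delta_0$. By (1), we may modify $k_0$ in a disc inside $\Delta_0$ so that $k_0\equiv g_0$. Then $k_0\in G_0'$.

Let $H$ be the group of compactly supported $C^r$-diffeomorphisms of the half-plane $\R\times[0,1)$, not required to commute with $T$. As in (1), orientation-preserving diffeomorphisms of the half-plane act trivially on $H/H'$ by conjugation. For $g\in G_0$, choose a diffeomorphism $g_+$ which is the identity for $x\ll0$ and near $y=1$, and which equals $g$ for $x\gg0$. If $g$ is supported in a disc or a half-disc, we may take $g_+=\prod_{i\ge0}T^i\tilde gT^{-i}$, where $\tilde g\in H$ is the restriction of $g$ to one lift of that set. In general $g_+$ exists by fragmentation.

The identity $[ab,T]=a[b,T]a^{-1}[a,T]$ shows that the class of $[g_+,T]$ in $H/H'$ does not depend on the choice of $g_+$, and that it defines a homomorphism on $G_0$. This homomorphism sends $k_0$ to the class of $\tilde k_0$. Hence $\tilde k_0\in H'$. The argument of (2), with a half-disc in place of a band, now writes $k_0$ as a product of two commutators supported in $\Delta_0$. The map $g_1$ is treated in the same way.
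\end{proof}

\begin{thebibliography}{99}

\bibitem{An} R. D. Anderson, \emph{The algebraic simplicity of certain groups of homeomorphisms}, Amer. J. Math. 80 (1958), 955--963.

\bibitem{BV} M. Bhat, N. G. Vlamis, \emph{Orientation-preserving homeomorphisms of Euclidean space are commutators}, arXiv:2311.00229.

\bibitem{BIP} D. Burago, S. Ivanov, L. Polterovich, \emph{Conjugation-invariant norms on groups of geometric origin}, Adv. Stud. Pure Math. 52 (2008), 221--250.

\bibitem{EHN} D. Eisenbud, U. Hirsch, W. Neumann, \emph{Transverse foliations of Seifert bundles and self homeomorphism of the circle}, Comment. Math. Helv. 56 (1981), 638--660.

\bibitem{FMN} F. Fournier-Facio, N. Monod, S. Nariman, with an appendix by A. Kupers, \emph{The bounded cohomology of transformation groups of Euclidean spaces and discs}, arXiv:2405.20395.

\bibitem{FY} K. Fukui, T. Yagasaki, \emph{Boundedness of diffeomorphism groups of manifold pairs -- Circle case}, arXiv:2501.11363.

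\bibitem{Gh} \'E. Ghys, \emph{Rigidit\'e diff\'erentiable des groupes fuchsiens}, Publ. Math. IH\'ES 78 (1993), 163--185.

\bibitem{Ma} J. N. Mather, \emph{Commutators of diffeomorphisms, I and II}, Comment. Math. Helv. 49 (1974), 512--528, and 50 (1975), 33--40.

\bibitem{Mil} E. Militon, \emph{Commutator length of annulus diffeomorphisms}, arXiv:1105.4443.

\bibitem{NY} S. Nariman, M. Yazdi, \emph{Problem list on foliations and diffeomorphism groups}, arXiv:2503.18274.

\bibitem{Ry} T. Rybicki, \emph{Commutators of diffeomorphisms of a manifold with boundary}, Ann. Polon. Math. 68 (1998), 199--210.

\bibitem{Th} W. Thurston, \emph{Foliations and groups of diffeomorphisms}, Bull. Amer. Math. Soc. 80 (1974), 304--307.

\bibitem{Ts} T. Tsuboi, \emph{Homeomorphism groups of commutator width one}, Proc. Amer. Math. Soc. 141 (2013), 1839--1847.

\end{thebibliography}

\end{document}
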